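\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator*{\osc}{osc}
\numberwithin{equation}{section}

\begin{document}

\title[The Calabi--Yau theorem on CR manifolds]
{The Calabi--Yau theorem on strictly pseudoconvex CR manifolds and its quaternionic counterpart}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Calabi--Yau theorem for the tangential complex Monge--Amp\`ere operator on every compact strictly pseudoconvex CR manifold. For any contact form $\theta$, any Hermitian form $\omega$ on the contact distribution and any smooth function $F$, the equation
$\theta\wedge(\omega+dd_b^cu)^n=e^{F+b}\,\theta\wedge\omega^n$
has a unique normalized smooth solution $(u,b)$. No symmetry, embeddability, curvature or torsion condition is assumed. The equation is fully nonlinear and only subelliptic. We prove the same theorem for Wang's quaternionic Monge--Amp\`ere operator on compact quotients of the Heisenberg group.
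\end{abstract}
\maketitle

\section{Introduction}

Monge--Amp\`ere operators built from horizontal vector fields arose in the study of convex functions on the Heisenberg group and other Carnot groups (cf.\ \cite{DGN} \cite{GT} \cite{GM} \cite{TZ}). For such operators one has comparison principles, Monge--Amp\`ere measures and continuous viscosity solutions \cite{BM}; see also \cite{LM} for CR invariant equations. Wang \cite{W} carried quaternionic pluripotential theory over to the Heisenberg group. He constructed the Monge--Amp\`ere measure and proved a minimum principle, leaving existence and regularity of solutions aside. He also raised the problem of a CR version of the complex theory. He observed that regularity is very difficult to approach there, because $\partial_b$ and $\overline\partial_b$ do not anticommute.

The central existence and regularity theorem for the complex Monge--Amp\`ere operator is Yau's solution of the Calabi conjecture \cite{Y}. It was extended to Hermitian manifolds by Tosatti and Weinkove \cite{TW}, and to almost Hermitian manifolds by Chu, Tosatti and Weinkove \cite{CTW}. In CR geometry the closest result is the transverse Calabi--Yau theorem of El Kacimi-Alaoui \cite{EK}. It applies to Sasakian manifolds and to data invariant under the Reeb flow, in which case the equation is elliptic on the local leaf space. We prove the theorem for the subelliptic equation itself, on an arbitrary compact strictly pseudoconvex CR manifold.

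Let $(M,H,J)$ be a smooth strictly pseudoconvex CR manifold of dimension $2n+1$, and let $\theta$ be a contact form with kernel $H$ and positive Levi form. Denote its Reeb field by $T$. For a real function $u$, let $d_b^cu$ be the $1$-form which equals $-\frac12du\circ J$ on $H$ and vanishes on $T$. Then
\[
 dd_b^cu|_H=\tfrac{\mathbf i}{2}\big(\partial_b\overline\partial_b-\overline\partial_b\partial_b\big)u
\]
is the real part of $\mathbf i\partial_b\overline\partial_bu$.

\begin{thm}\label{thm:CR}
Let $M$ be a compact connected strictly pseudoconvex CR manifold of dimension $2n+1$, without boundary, with contact form $\theta$. Let $\omega$ be a smooth positive $(1,1)$-form on $H$, for example $d\theta|_H$. For every real $F\in C^\infty(M)$ there is a unique pair $(u,b)\in C^\infty(M)\times\mathbb R$ such that
\begin{equation}\label{eq:CR}
 \theta\wedge(\omega+dd_b^cu)^n=e^{F+b}\,\theta\wedge\omega^n,\qquad
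 \omega+dd_b^cu|_H>0,\qquad \min_Mu=0 .
\end{equation}
\end{thm}

If the Reeb flow preserves $J$, $\omega$ and $F$, then it preserves $u$ by uniqueness. So Theorem \ref{thm:CR} contains the Sasakian case of \cite{EK}. On circle bundles it gives the theorems of \cite{Y} and \cite{TW} for projective manifolds.

Now let $\mathscr H$ be the Heisenberg group of dimension $4n+1$, with its standard horizontal fields $X_1,\dots,X_{4n}$. Put
$\overline{Q_l}=X_{4l+1}+\mathbf iX_{4l+2}+\mathbf jX_{4l+3}+\mathbf kX_{4l+4}$, $l=0,\dots,n-1$, and let $Q_l$ be its conjugate. The horizontal quaternionic Hessian of \cite{W} is the hyperhermitian matrix $(\overline{Q_l}Q_ku+8\delta_{lk}\mathbf i\partial_tu)$. It is left invariant, so it descends to quotients of $\mathscr H$.

\begin{thm}\label{thm:Q}
Let $M$ be the quotient of $\mathscr H$ by a cocompact lattice acting on the left. Let $(g_{lk})$ be a smooth positive definite hyperhermitian matrix function on $M$. For every real $F\in C^\infty(M)$ there is a unique pair $(u,b)\in C^\infty(M)\times\mathbb R$ such that $\min_Mu=0$ and
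\begin{equation}\label{eq:Q}
 \det\big(g_{lk}+\overline{Q_l}Q_ku+8\delta_{lk}\mathbf i\partial_tu\big)=e^{F+b}\det(g_{lk}),
\end{equation}
with the matrix on the left positive definite. Here $\det$ is the Moore determinant.
\end{thm}

This is the Heisenberg analogue of the quaternionic Calabi problem of Alesker and Verbitsky \cite{AV}, which was solved on hyperK\"ahler manifolds in \cite{Al} (flat case) and \cite{DS}.

Each step of the elliptic theory meets an obstacle here. We describe the replacements, together with the earlier ideas on which they draw.

\smallskip
{\it The uniform estimate.} Integration by parts produces uncontrolled terms in $Tu$. The approach through the Aleksandrov maximum principle, due to Cheng--Yau and B\l ocki \cite{Bl}, relies on the Euclidean gradient map. We use instead a weak Aleksandrov-type estimate in dual form, Proposition \ref{prop:equi}, and include a proof. It is a quantitative statement in the spirit of the absolute continuity theorems of \cite{DR} and \cite{DMMPR}. The proof uses square functions of the kind found in \cite{FKP} and \cite{To}. For kinetic equations, Aleksandrov and Harnack estimates with rough coefficients were obtained recently in \cite{HZ} and \cite{LMMNSZ}.

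\smallskip
{\it The second order estimate.} This is the main point. Yau's estimate of the trace does not close, because the torsion brings in the $(2,0)$ part of the Hessian. As in \cite{CTW}, we estimate the largest eigenvalue of the real Hessian. Commutators then force us to include the Reeb direction, in which there is no ellipticity. We measure the Hessian in a metric that stretches this direction by the size of the gradient, and we extend the extremal vector to a carefully chosen vector field. This field contains an infinitesimal rotation by $J$. Through the Levi form, the rotation produces a large favourable term whenever the extremal vector is not almost horizontal. Thus the noncommutativity of the horizontal fields is what makes the estimate work. The choice of the field was suggested by Krylov's quasiderivatives \cite{Kr} and by Kendall's rotation coupling of L\'evy areas \cite{Ke}. The gradient is then bounded by blow-up, following the scheme of \cite{HMW} and \cite{DK}.

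\smallskip
{\it Higher order estimates.} The upper bound for the Hessian gives a first order differential inequality for $Tu$, and from it a modulus of continuity. Blow-up limits therefore solve a Euclidean equation, to which the classical Evans--Krylov theorem applies.

\smallskip
Section 2 collects preliminaries and writes both equations in one form. Section 3 gives the uniform estimate. In Section 4 we bound the gradient, and the Hessian from above. Section 5 contains the higher order estimates and the proofs of Theorems \ref{thm:CR} and \ref{thm:Q}.

\section{Monge--Amp\`ere operators on CR manifolds and the Heisenberg group}

\subsection{The Heisenberg group}
Let $m$ be even and $J_0x=(-x_2,x_1,\dots,-x_m,x_{m-1})$. The Heisenberg group $\mathscr H$ is $\mathbb R^m\times\mathbb R$ with the product and left invariant fields
\[
 (x,t)(y,s)=(x+y,\,t+s+2J_0x\cdot y),\qquad X_j=\partial_{x_j}+2(J_0x)_j\partial_t .
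\]
The dilations are $\delta_r(x,t)=(rx,r^2t)$, and $Q=m+2$ is the homogeneous dimension. The gauge $\|(x,t)\|=(|x|^4+t^2)^{1/4}$ satisfies the triangle inequality. Put $D(z,r)=\{y:\|z^{-1}y\|<r\}$. We write $Xh=(X_jh)$ and $X^2h=\frac12(X_iX_jh+X_jX_ih)$.

The Folland--Stein spaces $S^{k,p}$ and $\Gamma^{k,\alpha}$ consist of the functions whose horizontal derivatives of order at most $k$ are in $L^p$, respectively $\alpha$-H\"older for the gauge distance. Locally $S^{1,p}\subset\Gamma^{0,1-Q/p}$ for $p>Q$ \cite{Fo}. We use the following linear theory; see \cite{BB1} \cite{BB2} for (1), \cite{Xu} \cite{BB3} for (2), and \cite{Fo} \cite{BB2} for (3).

\begin{prop}\label{prop:linear}
Let $U'\Subset U$ be balls in $\mathscr H$, and let $\mathcal L=\sum a^{ij}X_iX_j$ with $(a^{ij})$ symmetric and $\Lambda^{-1}I\le(a^{ij})\le\Lambda I$.

(1) If $a^{ij}\in VMO$ with respect to gauge balls and $1<p<\infty$, then for smooth $h$
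\[
 \|h\|_{S^{2,p}(U')}\le C\big(\|\mathcal Lh\|_{L^p(U)}+\|h\|_{L^p(U)}\big).
\]
The constant depends on the coefficients only through $\Lambda$ and their VMO modulus.

(2) Let $k\ge0$ and $0<\alpha<1$. If $h\in\Gamma^{2,\alpha}(U)$ and $a^{ij},\mathcal Lh\in\Gamma^{k,\alpha}(U)$, then
\[
 \|h\|_{\Gamma^{k+2,\alpha}(U')}\le C\big(\|\mathcal Lh\|_{\Gamma^{k,\alpha}(U)}+\|h\|_{L^\infty(U)}\big).
\]
The constant depends on the coefficients only through $\Lambda$ and their $\Gamma^{k,\alpha}$ norms.

(3) If the $a^{ij}$ are constant, then $\mathcal L$ has a fundamental solution which is homogeneous of degree $2-Q$ and smooth away from $0$. On the unit sphere, it and each of its derivatives are bounded in terms of $\Lambda$.
\end{prop}

\subsection{The Tanaka--Webster connection}
Let $M$ be as in Theorem \ref{thm:CR} and let $m$ be the rank of $H$. Extend the Levi metric $\langle e,e'\rangle=d\theta(e,Je')$ to $TM$ by declaring $T$ to be a unit normal to $H$. We use it to identify bilinear forms with endomorphisms. Tangent vectors are written as
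\[
 \xi=v+\zeta T,\qquad v\in H,\quad\zeta\in\mathbb R .
\]
The Tanaka--Webster connection $\nabla$ preserves $H$, $J$, $T$ and the metric (cf.\ \cite{DT}). Its torsion is given by
\begin{equation}\label{eq:torsion}
 \Tor(\xi,e)=\langle Jv,e\rangle T+\zeta\,\tau e,\qquad e\in H,
\end{equation}
for an endomorphism $\tau$ of $H$. It follows that $\nabla\Tor$ and the curvature $R$ take values in $H$. Put $\nabla^2h(\xi,\eta)=(\nabla_\xi dh)(\eta)$. Then
\begin{equation}\label{eq:skew}
 \nabla^2h(\xi,\eta)-\nabla^2h(\eta,\xi)=-dh(\Tor(\xi,\eta)).
\end{equation}
We denote by $D^2h$ the symmetric part of $\nabla^2h$, and by $D_H^2h$ its restriction to $H$.

The SubLaplacian $\triangle_b=\tr D_H^2$ is self-adjoint for the contact volume and has a smooth positive heat kernel. It maps $\Gamma^{k+2,\alpha}(M)$ onto the functions of mean zero in $\Gamma^{k,\alpha}(M)$ (cf.\ \cite{FS1} \cite{Bo}). If $a$ is smooth and positive definite on $H$, then every solution of $\tr(aD^2_Hh)=0$ on $M$ is constant, by Bony's maximum principle \cite{Bo}.

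By Darboux's theorem, $M$ has a finite atlas with values in $\mathscr H$ in which $\theta=\frac14(2J_0x\cdot dx-dt)$. We fix such an atlas, together with relatively compact subcharts which still cover $M$. In a chart the $X_j$ span $H$, we have $T=-4\partial_t$, and
\begin{equation}\label{eq:chart}
 D^2h(X_i,X_j)=(X^2h)_{ij}-\sum_k\Gamma_{ij}^kX_kh
\end{equation}
with smooth functions $\Gamma_{ij}^k$. The matrix of $J$ in a chart need not be $J_0$.

\subsection{The equation and its linearization}
In the {\it complex case} (Theorem \ref{thm:CR}) we have $m=2n$, and we put $\mathcal I=\{I,J\}$.

In the {\it quaternionic case} (Theorem \ref{thm:Q}) we have $m=4n$, and $M$ carries the standard CR structure. The frame $X_j$ is orthonormal and parallel, $\tau=0$ and $R=0$. This frame identifies $H$ with $\mathbb H^n$, and $J=J_0$ with left multiplication by $\mathbf i$. Let $\mathcal I$ consist of the right multiplications by $1,\mathbf i,\mathbf j,\mathbf k$.

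An endomorphism of $H$ is called {\it $\mathcal I$-linear} if it commutes with all elements of $\mathcal I$. In both cases $J$ is $\mathcal I$-linear. For a symmetric form $S$ on $H$, let $\pi(S)$ be the average of $S(\iota\,\cdot,\iota\,\cdot)$ over $\iota\in\mathcal I$. The map $\pi$ is parallel, and it is the orthogonal projection onto the $\mathcal I$-linear symmetric endomorphisms.

In the complex case, \eqref{eq:torsion} and \eqref{eq:skew} give $dd_b^cu(\cdot,J\cdot)=\pi(D_H^2u)$ on $H$, and we put $g=\omega(\cdot,J\cdot)$. In the quaternionic case, the real quadratic form of the horizontal quaternionic Hessian is $4\pi(D_H^2u)$ by \cite[\S4.2]{W}, and we let $4g$ be the real quadratic form of $(g_{lk})$. The real determinant is the square of the complex determinant, respectively the fourth power of the Moore determinant. So after multiplying $F$ and $b$ by $2$ or $4$, both \eqref{eq:CR} and \eqref{eq:Q} become
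\begin{equation}\label{eq:main}
 W:=g+\pi(D_H^2u)>0,\qquad \log\det W=f:=\log\det g+F+b .
\end{equation}

Until the end of Subsection 5.2, $(u,b)$ is a smooth solution of \eqref{eq:main} with $\min u=0$. The letters $C,c$ denote positive constants which depend only on $M,\theta,g$ and on bounds for $F$ and its derivatives. Evaluating \eqref{eq:main} at the extrema of $u$ gives $|b|\le\max|F|$. Define
\[
 \sigma=\frac1{\tr W^{-1}},\qquad a=\sigma W^{-1},\qquad Lh=\tr(aD_H^2h).
\]
Then $a$ is positive and $\mathcal I$-linear, and $\tr a=1$. At a given point, $e_1,\dots,e_m$ denotes an orthonormal basis of $H$ with $ae_k=a_ke_k$. For a covector $\ell$ put $|\ell|_a^2=\sum a_k\ell(e_k)^2$, and likewise for vectors. Choose $c_0>0$ with $g\ge c_0I$. Since $aW=\sigma I$, we have
\begin{equation}\label{eq:Lu}
 Lu\le m\sigma-c_0,\qquad \sigma^m=e^f\det a\le C\lambda_{\min}(a)\le C .
\end{equation}
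Moreover $W\ge\sigma I$ and $\det W\le C$. Hence
\begin{equation}\label{eq:nondeg}
 \sigma\ge c\quad\Longrightarrow\quad W\le CI\ \text{ and }\ a\ge C^{-1}I .
\end{equation}
By \eqref{eq:chart}, in a chart $L=\sum a^{ij}X_iX_j+\sum b^iX_i$ with $|a^{ij}|,|b^i|\le C$ and $(a^{ij})\ge c\lambda_{\min}(a)I$.

\section{The uniform estimate}

\subsection{Positive matrix measures on the Heisenberg group}
In this subsection constants depend only on $m$ and on the indicated parameters.

\begin{prop}\label{prop:equi}
Let $\mathsf M=(\mathsf M^{ij})$ be a measure on $\mathscr H$ with values in the nonnegative symmetric $m\times m$ matrices, and put $\mu=\tr\mathsf M$. Let $\nu$ be a nonnegative measure. Assume that $\mu$ and $\nu$ have mass at most $1$ and that
\begin{equation}\label{eq:constraint}
 \Big|\sum_{i,j}\int X_iX_jh\,d\mathsf M^{ij}\Big|\le\int\big(|h|+|Xh|\big)\,d\nu,\qquad h\in C_0^\infty(\mathscr H).
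\end{equation}
Let $\varrho$ be a nonnegative measure with $\varrho I\le\mathsf M$. Then for every $\delta>0$ and every open set $E$,
\[
 \varrho(E)\le5\delta+C_\delta|E| .
\]
\end{prop}

\begin{proof}
We may assume $\mu\ne0$. Let $p_s$ be the heat kernel of $\sum X_j^2$. The function $p_1$ is a positive Schwartz function, invariant under $z\mapsto z^{-1}$ (cf.\ \cite{FS2}). Define the Poisson kernel by
\[
 P_r=\frac r{2\sqrt\pi}\int_0^\infty s^{-3/2}e^{-r^2/4s}p_s\,ds .
\]
It is a symmetric probability density, $P_r*P_s=P_{r+s}$, and it is annihilated by $\widetilde\triangle=\partial_r^2+\sum X_j^2$. By the formula and scaling, $P_r(z)$ is comparable to $r(r+\|z\|)^{-Q-1}$. The function $r\partial_rP_r$ obeys the same upper bound. In these upper bounds, each left or right invariant horizontal derivative gains a factor $(r+\|z\|)^{-1}$.

For a measure $\mu$ write $\mu_r(z)=\int P_r(y^{-1}z)\,d\mu(y)$, and put $\mathsf a_r=\mathsf M_r/\mu_r$. This is a nonnegative matrix of trace $1$. Let $\mathcal T(z,r)$ be the set of smooth functions $\phi$ such that, with $d(y)=r+\|z^{-1}y\|$,
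\[
 |\phi(y)|\le\frac r{d(y)^{Q+1}},\qquad
 |\phi(yy')-\phi(y)|\le\frac{r\|y'\|^{1/2}}{d(y)^{Q+3/2}}\quad\text{for }\|y'\|\le\frac{d(y)}2 .
\]
Define
\begin{align*}
 \mathcal A(z,r)&=\sup\Big\{\Big|\int\phi\,d\mu\Big|:\ \phi\in\mathcal T(z,r),\ \int\phi\,dy=0\Big\},\\
 \mathcal B(z,r)&=\sup\Big\{\Big|\int\phi\,d\big(\mathsf M-\mathsf a_r(z)\mu\big)\Big|:\ \phi\in\mathcal T(z,r)\Big\}.
\end{align*}
The bounds on the kernel give, for $0<\varepsilon<1$,
\begin{equation}\label{eq:basic}
 r\big(|\partial_r\mu_r|+|X\mu_r|\big)\le C\mathcal A(\cdot,r)\le C'\mu_r,\qquad \mu_{\varepsilon r}\ge c\,\varepsilon\mu_r .
\end{equation}

{\it Step 1.} We claim that
\begin{equation}\label{eq:B}
 \int_0^\infty\!\!\int\frac{\mathcal B(z,r)^2}{\mu_r(z)}\,dz\,\frac{dr}r\le C .
\end{equation}
Let $\phi\in\mathcal T(z,r)$ and $s\le r$. Splitting $\int|\phi(yy')-\phi(y)|P_s(y')\,dy'$ at $\|y'\|=d(y)/2$, we get
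\[
 |\phi-\phi*P_s|(y)\le C(s/r)^{1/2}P_r(y^{-1}z).
\]
Put $\mathsf D=\mathsf M-\mathsf a_r(z)\mu$ and $r_j=2^{-j}r$. By the semigroup property,
\[
 \int\phi\,d\mathsf D=\int\phi\,\mathsf D_{r_1}\,dy+\sum_{j\ge2}\int(\phi-\phi*P_{r_j})\,\mathsf D_{r_j}\,dy .
\]
Since $P_r\le CP_{r-r_j}$ for $j\ge1$, it follows that
\[
 \mathcal B(z,r)\le C\sum_{j\ge1}2^{-j/2}\int|\mathsf a_{r_j}(y)-\mathsf a_r(z)|\,\mu_{r_j}(y)P_{r-r_j}(y^{-1}z)\,dy .
\]
The measure $\mu_{r_j}(y)P_{r-r_j}(y^{-1}z)\,dy$ has mass $\mu_r(z)$, and the mean of $\mathsf a_{r_j}$ with respect to it is $\mathsf a_r(z)$. So, with Hilbert--Schmidt norms, the Cauchy--Schwarz inequality gives
\[
 \frac{\mathcal B(\cdot,r)^2}{\mu_r}\le C\sum_{j\ge1}2^{-j/2}\Big[\big(|\mathsf a_{r_j}|^2\mu_{r_j}\big)*P_{r-r_j}-|\mathsf a_r|^2\mu_r\Big].
\]
Each bracket is nonnegative. Its integral over $\mathscr H$ is $\mathcal E(r_j)-\mathcal E(r)$, where $\mathcal E(r)=\int|\mathsf a_r|^2\mu_r\,dz\in[0,1]$. Since $\int_0^\infty(\mathcal E(2^{-j}r)-\mathcal E(r))\frac{dr}r\le j\log2$, we obtain \eqref{eq:B}.

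\smallskip
{\it Step 2.} Let $r\le1$, $\varepsilon\le\frac14$, and suppose that $\mathsf a_r(z)\ge\delta I$. We claim that
\begin{equation}\label{eq:decay}
 \mathcal A(z,\varepsilon r)\le C_\delta\,\varepsilon^{3/4}\mathcal A(z,r)+C_{\delta,\varepsilon}\big(\mathcal B(z,r)+r\nu_r(z)\big).
\end{equation}
Translate and dilate so that $z=0$ and $r=1$. Then \eqref{eq:constraint} holds with $\nu$ multiplied by the original value of $r$, which accounts for the factor $r$ in \eqref{eq:decay}.

Let $\phi\in\mathcal T(0,\varepsilon)$ have integral zero. Let $\Gamma$ be the fundamental solution of $\mathcal L=\sum\mathsf a_1^{ij}(0)X_iX_j$, and put $h=\phi*\Gamma$. Then $h$ is smooth and $\mathcal Lh=\phi$. For $\frac12\le\|y\|\le4$, Proposition \ref{prop:linear} (3) gives
\begin{align*}
 |h(y)|&=\Big|\int\phi(y')\big(\Gamma(y'^{-1}y)-\Gamma(y)\big)\,dy'\Big|\\
 &\le C_\delta\int_{\|y'\|\le1/4}|\phi(y')|\,\|y'\|\,dy'+C_\delta\varepsilon\le C_\delta\,\varepsilon\log\frac1\varepsilon .
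\end{align*}
On this annulus the $\Gamma^{0,1/2}$ norm of $\phi$ is at most $C\varepsilon$. By Proposition \ref{prop:linear} (2), the $\Gamma^{2,1/2}$ norm of $h$ is at most $C_\delta\varepsilon^{3/4}$ on $\{\frac34\le\|y\|\le3\}$, and at most $C_{\delta,\varepsilon}$ on $D(0,3)$.

Take $\chi\in C_0^\infty(D(0,2))$ equal to $1$ on $D(0,1)$, and write
\[
 \phi=\mathcal L(\chi h)+\phi',\qquad \phi'=(1-\chi)\phi-[\mathcal L,\chi]h .
\]
Then $\int\phi'=0$ and $\phi'\in C_\delta\varepsilon^{3/4}\mathcal T(0,1)$. Moreover,
\[
 \int\mathcal L(\chi h)\,d\mu=\sum\int X_iX_j(\chi h)\,d\mathsf M^{ij}-\sum\int X_iX_j(\chi h)\,d\big(\mathsf M^{ij}-\mathsf a_1^{ij}(0)\mu\big).
\]
The first sum is estimated by \eqref{eq:constraint}. The second is bounded by $C_{\delta,\varepsilon}\mathcal B(0,1)$, since $X_iX_j(\chi h)\in C_{\delta,\varepsilon}\mathcal T(0,1)$. This proves \eqref{eq:decay}.

\smallskip
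{\it Step 3.} Let $\vartheta$ be a Lipschitz function of a symmetric matrix, with values in $[0,1]$, which vanishes when $\lambda_{\min}\le\delta$ and equals $1$ when $\lambda_{\min}\ge2\delta$. Put
\[
 \mathcal A^*(z,r)=\vartheta(\mathsf a_r(z))\mathcal A(z,r),\qquad \mathcal J(r)=\int\frac{\mathcal A^*(z,r)^2}{\mu_r(z)}\,dz .
\]
Note that $\mathcal J\le C$ by \eqref{eq:basic}. We claim that
\begin{equation}\label{eq:A}
 \int_0^1\mathcal J(r)\frac{dr}r\le C_\delta .
\end{equation}
The function $y\mapsto P_{\varepsilon r}(y^{-1}z)$ belongs to $C_\varepsilon\mathcal T(z,r)$. Hence $\mu_{\varepsilon r}|\mathsf a_{\varepsilon r}-\mathsf a_r|\le C_\varepsilon\mathcal B(\cdot,r)$. By \eqref{eq:basic},
\[
 \mathcal A^*(\cdot,\varepsilon r)\le\vartheta(\mathsf a_r)\mathcal A(\cdot,\varepsilon r)+C_{\delta,\varepsilon}\mathcal B(\cdot,r).
\]
So \eqref{eq:decay} holds at every point $z$ with $\mathcal A^*$ in place of $\mathcal A$. Multiply it by $\mathcal A^*(\cdot,\varepsilon r)/\mu_{\varepsilon r}$, which is bounded. Young's inequality and $\mu_{\varepsilon r}\ge c\varepsilon\mu_r$ give
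\[
 \frac{\mathcal A^*(\cdot,\varepsilon r)^2}{\mu_{\varepsilon r}}\le C_\delta\,\varepsilon^{1/2}\frac{\mathcal A^*(\cdot,r)^2}{\mu_r}
 +C_{\delta,\varepsilon}\Big(\frac{\mathcal B(\cdot,r)^2}{\mu_r}+r\nu_r\Big).
\]
Fix $\varepsilon$ with $C_\delta\varepsilon^{1/2}\le\frac12$. Integrate against $dz\,dr/r$ over $r_0<r<1$, and use \eqref{eq:B} and $\mathcal J\le C$. Absorbing the first term on the right and letting $r_0\to0$, we obtain \eqref{eq:A}.

\smallskip
{\it Step 4.} For $N\ge1$ put
\[
 \Psi_0=2\delta\mu_r+\frac1N\mu_r\log(1+\mu_r),\qquad \Psi=\min\{\lambda_{\min}(\mathsf M_r),\Psi_0\}.
\]
The function $\lambda_{\min}(\mathsf M_r)$ is the infimum of countably many $\widetilde\triangle$-harmonic functions $\mathsf M_re\cdot e$. By \eqref{eq:basic}, $\widetilde\triangle\Psi_0\le C\mathcal A^2/(Nr^2\mu_r)$. On the set where $\Psi_0\le\lambda_{\min}(\mathsf M_r)$ we have $\mathcal A=\mathcal A^*$. Apply Kato's inequality to finite minima and pass to the limit. This gives
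\[
 \widetilde\triangle\Psi\le\frac{C(\mathcal A^*)^2}{Nr^2\mu_r}
\]
in the sense of distributions. Since $0\le\Psi\le\mu_r$, we may integrate in $z$. The continuous function $\psi(r)=\int\Psi(z,r)\,dz$ then satisfies $\psi''\le C\mathcal J(r)/(Nr^2)$. Thus $\psi-k$ is concave on $(0,1]$, where
\[
 0\le k(r):=\frac CN\int_r^1(s-r)\frac{\mathcal J(s)}{s^2}\,ds\le\frac{C_\delta}N
\]
by \eqref{eq:A}. We have $(\psi-k)(1)\ge0$. Also $\psi(\frac12)\le2\delta+C/N$, because $\mu_{1/2}\le C$. By concavity, for $r<\frac12$,
\[
 \psi(r)\le2\psi(\tfrac12)+k(r)\le4\delta+C_\delta/N .
\]
Fix $N$ so that the right side is at most $5\delta$. Where $\mu_r>e^N$ we have $\Psi=\lambda_{\min}(\mathsf M_r)$. So $\varrho_r\le\lambda_{\min}(\mathsf M_r)\le\Psi+e^N$ everywhere, and $\int_E\varrho_r\le5\delta+e^N|E|$. Let $r\to0$.
\end{proof}

\subsection{The oscillation of the solution}

\begin{prop}\label{prop:C0}
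We have $0\le u\le C$, where $C$ depends on $F$ only through $\max|F|$.
\end{prop}

\begin{proof}
By \eqref{eq:Lu} and Young's inequality, $Lu\le C_0\lambda_{\min}(a)-c_0/2$. Let $u(z_0)=0$. The maximum principle gives $\max|h|\le\max|h-Lh|$ for smooth $h$. So the functional $h-Lh\mapsto h(z_0)$ is well defined, has norm $1$, and takes the value $1$ on the constant $1$. By the Hahn--Banach theorem there is a probability measure $\mu$ on $M$ with
\begin{equation}\label{eq:green}
 \int(h-Lh)\,d\mu=h(z_0),\qquad h\in C^\infty(M).
\end{equation}
Taking $h=u$, we get $\int(u+c_0/2-C_0\lambda_{\min}(a))\,d\mu\le0$. Since $u\ge0$ and $\lambda_{\min}(a)\le1$, the set $E=\{u<C_0\}$ satisfies
\begin{equation}\label{eq:mass}
 \int_E\lambda_{\min}(a)\,d\mu\ge\frac{c_0}{2C_0}.
\end{equation}

Let $\chi$ belong to a partition of unity subordinate to the atlas. In the corresponding chart put $\mathsf M^{ij}=\chi a^{ij}\mu$. Applying \eqref{eq:green} to $\chi h$, we see that \eqref{eq:constraint} holds with $\nu$ equal to the restriction of $C(\mu+\delta_{z_0})$ to the chart. After division by a constant, Proposition \ref{prop:equi} applies with $\varrho=c\chi\lambda_{\min}(a)\mu$. Summing over the charts, we find that the left side of \eqref{eq:mass} is at most $C\delta+C_\delta\operatorname{vol}(E)$. A small $\delta$ gives $\operatorname{vol}(E)\ge c$.

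Finally $\triangle_bu\ge-\tr g\ge-C$, so $u\le e^{\triangle_b}u+C$. Evaluate this at a maximum point of $u$. Since the heat kernel at time $1$ has a positive lower bound, we get $\int_M(\max u-u)\le C$. Hence $(\max u-C_0)\operatorname{vol}(E)\le C$.
\end{proof}

\section{The gradient estimate and the upper bound for the Hessian}

\begin{prop}\label{prop:C2}
In both cases, $|du|\le C$ and $D^2u(\xi,\xi)\le C|\xi|^2$ for all $\xi\in TM$.
\end{prop}

Throughout this section we use the notation
\[
 K=1+\max_M|du|,\qquad\beta=|du|^2,\qquad G^2=\sum_ka_k|\nabla_{e_k}du|^2 .
\]
These norms include the Reeb components. By \eqref{eq:skew},
\begin{equation}\label{eq:G}
 |D^2u(\xi,\cdot)|_a\le(G+CK)|\xi| .
\end{equation}

\subsection{Differentiating the equation}
For a unit vector $e\in H$, the derivative of \eqref{eq:skew} and the Ricci identity give
\[
 (\nabla^2_{e,e}du)(\xi)=(\nabla_\xi D^2u)(e,e)-2\nabla^2u\big(e,\Tor(e,\xi)\big)+O(|\xi||du|).
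\]
By \eqref{eq:main}, $\sum a_k(\nabla_\xi D^2u)(e_k,e_k)=\sigma\,df(\xi)-\tr(a\nabla_\xi g)=O(|\xi|)$. Therefore
\begin{equation}\label{eq:first}
 \Big|\sum_ka_k\nabla^2_{e_k,e_k}du\Big|\le C(1+|du|+G).
\end{equation}
Since $\nabla$ is a metric connection, it follows that
\begin{equation}\label{eq:beta}
 L\beta\ge G^2-CK^2,\qquad|d\beta|_a^2\le4K^2G^2 .
\end{equation}

The next lemma is our form of the twice differentiated equation. The endomorphism $B$ is a free parameter.

\begin{lem}\label{lem:second}
Let $\xi\in T_{z_0}M$, and let $B$ be an $\mathcal I$-linear endomorphism of $H_{z_0}$. There is a vector field $V$ near $z_0$ with $V(z_0)=\xi$ such that, for all $e\in H_{z_0}$,
\begin{equation}\label{eq:V}
\begin{split}
 \nabla_eV&=Be-\Tor(\xi,e),\\
 \nabla^2_{e,e}V&=-\Tor(\nabla_eV,e)-(\nabla_e\Tor)(\xi,e)-R(\xi,e)e .
\end{split}
\end{equation}
For such a field we have, at $z_0$,
\begin{equation}\label{eq:second}
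 L\big(D^2u(V,V)\big)\ge-C(|\xi|+|B|)^2-C|\xi|(|\xi|+|B|)(G+K).
\end{equation}
\end{lem}

\begin{proof}
The field exists because its first and symmetrized second covariant derivatives at a point can be prescribed freely.

Fix a unit vector $e\in H_{z_0}$. Let $c(r)$ be the $\nabla$-geodesic with $c'(0)=e$, and let $\Theta(s,r)=\exp_{c(r)}(sV)$. Put $S=\partial_s\Theta$, $E=\partial_r\Theta$ and $Z=\nabla_rE$. Since $\nabla_sS=0$, we have
\begin{align*}
 \nabla_sE&=\nabla_rS+\Tor(S,E),\\
 \nabla_s^2E&=R(S,E)S+(\nabla_S\Tor)(S,E)+\Tor(S,\nabla_sE),\\
 \nabla_sZ&=\nabla_r\nabla_sE+R(S,E)E,\\
 \nabla_s^2Z&=\nabla_r\nabla_s^2E+R(S,E)\nabla_sE+\nabla_s\big(R(S,E)E\big).
\end{align*}
At $s=r=0$, the conditions \eqref{eq:V} say exactly that $\nabla_sE=Be$ and $\nabla_sZ=0$. Also $Z=0$ there, and $\nabla_r\nabla_sE=-R(\xi,e)e$. Substituting these values, we find at $s=r=0$
\begin{equation}\label{eq:jacobi}
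 |\nabla_s^2E|+|\nabla_s^2Z|\le C|\xi|(|\xi|+|B|).
\end{equation}
Indeed, the only term which could be quadratic in $B$ is $\Tor(\nabla_eV,Be)$, and $\Tor(Be,Be)=0$.

Now $\partial_s^2(u\circ\Theta)=D^2u(V,V)$ at $s=0$, and $\partial_r^2(u\circ\Theta)=D^2u(E,E)+du(Z)$. Trivialize $TM$ along the curve $\Theta(s,0)$ by parallel transport. Computing $\partial_r^2\partial_s^2(u\circ\Theta)$ at $(0,0)$ in two ways gives
\begin{multline*}
 D^2\big(D^2u(V,V)\big)(e,e)=\frac{d^2}{ds^2}\Big|_{s=0}D^2u_{\Theta(s,0)}(e+sBe,e+sBe)\\
 +2D^2u(e,\nabla_s^2E)+du(\nabla_s^2Z).
\end{multline*}
Take $e=e_k$, multiply by $a_k$ and sum. By \eqref{eq:G} and \eqref{eq:jacobi}, the last two terms contribute at most the last term of \eqref{eq:second}. The curve $\Theta(s,0)$ does not depend on $e$, and $a_s=(I+sB)a(I+sB)^t$ is $\mathcal I$-linear. So the first term contributes the second derivative of $\tr(a_sW)-\tr(a_sg)$ along this curve. By the inequality between the arithmetic and geometric means,
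\[
 \tr(a_sW)\ge m(\det a)^{1/m}\,|\det(I+sB)|^{2/m}\,e^{f(\Theta(s,0))/m},
\]
with equality at $s=0$. The second derivatives at $s=0$ of the right side and of $\tr(a_sg)$ are $O((|\xi|+|B|)^2)$. This proves \eqref{eq:second}.
\end{proof}

\subsection{The complex case}
Here $a$ commutes with $J$, so that $|Jv|_a=|v|_a$.

\begin{lem}\label{lem:T}
We have $K\le CK_H$, where $K_H=1+\max|d_Hu|$ and $d_Hu$ is the restriction of $du$ to $H$.
\end{lem}

\begin{proof}
Write $G^2=G_H^2+G_T^2$ according to the horizontal and Reeb components of $\nabla_{e_k}du$. By \eqref{eq:torsion} and \eqref{eq:skew}, $Tu=\nabla^2u(Je_k,e_k)-\nabla^2u(e_k,Je_k)$. Averaging with the weights $a_k$ gives $|Tu|\le2G_H$. Put $\beta'=|d_Hu|^2+\delta(Tu)^2$. By \eqref{eq:first},
\[
 L\beta'\ge2G_H^2+2\delta G_T^2-C(K_H+\delta G_H)(K_H+G_H+G_T)\ge G_H^2-C'K_H^2
\]
for a small fixed $\delta>0$. At a maximum point of $\beta'$ we get $|Tu|\le2G_H\le CK_H$. Hence $\beta'\le CK_H^2$ on $M$.
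\end{proof}

\begin{lem}\label{lem:hessian}
We have $D^2u(\xi,\xi)\le CK^2\big(|v|^2+K^2\zeta^2\big)$ for all $\xi=v+\zeta T$.
\end{lem}

\begin{proof}
Let $A\ge1$ and $N\ge16A^2$ be constants to be chosen. Up to \eqref{eq:key}, no constant $C$ depends on them. Put
\[
 \kappa=NK^2,\qquad\Phi(\xi)=|v|^2+\kappa\zeta^2,\qquad\varphi=-Au+\frac{\beta}{24K^2}.
\]
Let $e^\varphi D^2u(\xi,\xi)$ attain its maximum over $\{\Phi=1\}\subset TM$ at $(z_0,\xi)$, and put $\lambda=D^2u(\xi,\xi)$. By Proposition \ref{prop:C0}, it suffices to prove $\lambda\le CK^2$ for one admissible choice of $A$ and $N$. So assume that $\lambda\ge N_1\kappa$, where $N_1\ge1$ is a large constant. Put $y=\kappa\zeta^2=1-|v|^2$. The Lagrange condition gives $D^2u(\xi,e)=\lambda\langle v,e\rangle$ for $e\in H$. By \eqref{eq:G},
\begin{equation}\label{eq:eigen}
 \lambda|v|_a\le G+CK .
\end{equation}

Put $\ell=-\frac A2d_Hu(z_0)$, so that $|\ell|^2\le\kappa/64$. We apply Lemma \ref{lem:second} with
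\[
 B=B_1-\tfrac12\kappa\zeta J,\qquad B_1e=\ell(e)v-\ell(Je)Jv .
\]
This endomorphism commutes with $J$, and $|B|\le C\sqrt\kappa$. The part $B_1$ will cancel the gradient of the weight $\varphi$, and the rotation will control $\zeta$. Let $q=\Phi(V)$. Near $z_0$ we have $D^2u(V,V)\le\lambda e^{\varphi(z_0)-\varphi}q$, with equality at $z_0$. Apply $L$ and use \eqref{eq:second}. At $z_0$ this gives
\begin{equation}\label{eq:max}
 -C\frac{\kappa+\sqrt\kappa\,(G+K)}\lambda\le-L\varphi+|d\varphi|_a^2-2\langle d\varphi,dq\rangle_a+Lq .
\end{equation}

We compute $dq$ and $Lq$. Let $e\in H_{z_0}$ be a unit vector. By \eqref{eq:torsion} and \eqref{eq:V},
\[
 \nabla_eV=Be-\zeta\tau e-\langle Jv,e\rangle T .
\]
Recall that $\nabla\Tor$ and $R$ take values in $H$. So the horizontal part of $\nabla^2_{e,e}V$ is $O(1)$, and
\[
 \theta(\nabla^2_{e,e}V)=-\langle JBe,e\rangle+O(|\zeta|)=-\tfrac12\kappa\zeta-\langle JB_1e,e\rangle+O(|\zeta|).
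\]
First, on $H$,
\[
 dq=2|v|^2\ell+\rho,\qquad\rho(e)=-\kappa\zeta\langle Jv,e\rangle+O(|\zeta|).
\]
Next, put $\mathcal R=1+\kappa|v|_a^2+\kappa|\zeta||\ell||v|_a$. Note that
\[
 |\zeta||B|\le C,\qquad\sum a_k|B_1e_k|^2=2|v|^2|\ell|_a^2,\qquad\sum a_k|\langle B_1e_k,Je_k\rangle|\le2|\ell||v|_a .
\]
Therefore
\begin{align*}
 Lq&=2\sum_ka_k\Big(|Be_k-\zeta\tau e_k|^2+\kappa\langle Jv,e_k\rangle^2+\langle v,\nabla^2_{e_k,e_k}V\rangle+\kappa\zeta\,\theta(\nabla^2_{e_k,e_k}V)\Big)\\
 &=4|v|^2|\ell|_a^2+\tfrac12\kappa^2\zeta^2-\kappa^2\zeta^2+O(\mathcal R)
 =4|v|^2|\ell|_a^2-\tfrac12\kappa y+O(\mathcal R).
\end{align*}

On $H$ we have $d\varphi=2\ell+p$ with $p=d\beta/(24K^2)$. Also $|\rho|_a^2+|\ell||\rho|_a\le C\mathcal R$. It follows that
\begin{align*}
 |d\varphi|_a^2-2\langle d\varphi,dq\rangle_a+Lq
 &=4y|\ell|_a^2+4y\langle\ell,p\rangle_a+|p|_a^2-2\langle2\ell+p,\rho\rangle_a-\tfrac12\kappa y+O(\mathcal R)\\
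 &\le8y|\ell|^2+3|p|_a^2-\tfrac12\kappa y+C\mathcal R\\
 &\le3|p|_a^2-\tfrac14\kappa y+C\big(1+\kappa|v|_a^2\big).
\end{align*}
In the last line we used $8|\ell|^2\le\kappa/8$ and $C\kappa|\zeta||\ell||v|_a\le\frac18\kappa y+C'|\ell|^2|v|_a^2$.

By \eqref{eq:Lu} and \eqref{eq:beta},
\[
 L\varphi-3|p|_a^2\ge A(c_0-m\sigma)+\frac{G^2}{48K^2}-C .
\]
Insert these estimates into \eqref{eq:max}, and use \eqref{eq:eigen} and $\lambda\ge N_1\kappa\ge N_1K^2$. We get
\[
 A(c_0-m\sigma)+\frac{G^2}{48K^2}+\frac{\kappa y}4\le C+\frac C{N_1}\frac{G^2}{K^2}.
\]
Fix $N_1$ so large that
\begin{equation}\label{eq:key}
 A(c_0-m\sigma)+\frac{G^2}{96K^2}+\frac{\kappa y}4\le C_1,
\end{equation}
where $C_1\ge c_0$ does not depend on $A$ and $N$.

Now take $A=2C_1/c_0$. Then $m\sigma\ge c_0/2$ at $z_0$, so $a\ge cI$ there by \eqref{eq:nondeg}. Since $\sigma\le C$, \eqref{eq:key} also gives $G\le CK$ and $\kappa y\le C$, with $C$ independent of $N$. Take $N$ so large that $y\le\frac12$. Then $|v|_a\ge c$, and \eqref{eq:eigen} gives $\lambda\le CK$. In all cases, therefore, $\lambda\le CK^2$.
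\end{proof}

{\it Proof of Proposition \ref{prop:C2} in the complex case.}
By Lemma \ref{lem:hessian} it remains to bound $K$. Since $\triangle_bu\ge-C$, that lemma gives $|D_H^2u|\le CK^2$. Hence $|X_iX_ju|\le CK^2$ in charts.

Suppose that $K_k\to\infty$ along a sequence of solutions $u_k$ with uniformly controlled data. By Lemma \ref{lem:T} there are points $z_k$ with $|Xu_k(z_k)|\ge cK_k$. We may assume that they converge to a point $z_\infty$ in a chart. Put $U_k(z)=u_k(z_k\delta_{1/K_k}z)$. On each compact subset of $\mathscr H$, for large $k$,
\[
 |U_k|+|XU_k|+|X_iX_jU_k|\le C,\qquad|\partial_tU_k|\le C/K_k,\qquad|XU_k(0)|\ge c .
\]
So a subsequence converges locally uniformly, together with its horizontal gradient, to a bounded nonconstant function $U(x)$ on $\mathbb R^m$. Divide the inequality $W>0$ by $K_k^2$ and use \eqref{eq:chart}. In the limit, the complex Hessian of $U$ for the constant complex structure $J(z_\infty)$ is nonnegative in the sense of distributions. But a bounded plurisubharmonic function on $\mathbb C^n$ is constant. This is a contradiction.
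\hfill$\Box$

\subsection{The quaternionic case}
Here $a$ need not commute with $J$. On the other hand the connection is flat, which allows us to use a small weight.

\smallskip
{\it Proof of Proposition \ref{prop:C2} in the quaternionic case.}
Put
\[
 \Phi(\xi)=|v|^4+\kappa^2\zeta^4,\qquad\Lambda=\max_{\Phi(\xi)\le1}D^2u(\xi,\xi),\qquad\varphi=-Au+\varepsilon\frac\beta{K^2}.
\]
Fix $A>0$ with $A\max u\le\frac1{16}$, by Proposition \ref{prop:C0}. Then fix $\varepsilon,\kappa\in(0,\frac1{16})$ with $C\varepsilon+12\kappa\le Ac_0/2$, where $C$ is the constant in \eqref{eq:beta}. We claim that $\Lambda\le CK$. Suppose instead that $\Lambda/K\to\infty$ along a sequence of solutions with uniformly controlled data.

Let $\Lambda^{-1}D^2u(\xi,\xi)-\Phi(\xi)+\varphi$ attain its maximum over $TM$ at $(z_0,\xi)$. The maximum of $\Lambda^{-1}D^2u(\xi,\xi)-\Phi(\xi)$ is $\frac14$, and $\osc\varphi\le\frac18$. So $\Phi(\xi)^{1/2}-\Phi(\xi)\ge\frac18$, and hence $\frac1{64}\le\Phi(\xi)\le1$. Differentiating in $v$ and using \eqref{eq:G}, we get
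\begin{equation}\label{eq:eigen2}
 \Lambda|v|^2|v|_a\le C(G+K).
\end{equation}

Apply Lemma \ref{lem:second} with $B=\gamma J$, where $\gamma\in\mathbb R$. For a unit vector $e\in H_{z_0}$, \eqref{eq:V} reads
\[
 \nabla_eV=\gamma Je-\langle Jv,e\rangle T,\qquad\nabla^2_{e,e}V=\gamma T .
\]
Therefore $L\Phi(V)\le12\gamma^2|v|^2+12\kappa+4\kappa^2\zeta^3\gamma$. The function $\Lambda^{-1}D^2u(V,V)-\Phi(V)+\varphi$ has a maximum at $z_0$. By \eqref{eq:Lu}, \eqref{eq:beta} and \eqref{eq:second}, for every $\gamma$,
\begin{equation}\label{eq:key2}
 A\Big(\frac{c_0}2-m\sigma\Big)+\varepsilon\frac{G^2}{K^2}\le12\gamma^2|v|^2+4\kappa^2\zeta^3\gamma+C_\gamma\frac{G+K}\Lambda .
\end{equation}
First take $\gamma=0$. Far out in the sequence this gives $G\le CK$ and $\sigma\ge c$, so that $a\ge cI$ at $z_0$. By \eqref{eq:eigen2}, $|v|\to0$. Hence $|\zeta|\ge c$. Now take $\gamma=-\gamma_0\operatorname{sign}\zeta$ with $\gamma_0>0$ fixed. The left side of \eqref{eq:key2} is at least $-C$, while the right side is at most $-c\gamma_0+o(1)$. For large $\gamma_0$ this is a contradiction, and the claim follows.

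Thus $D^2u(\xi,\xi)\le CK|\xi|^2$. Follow the unit speed $\nabla$-geodesic which starts at a maximum point of $|du|$ in the direction of steepest descent. We obtain
\[
 0\le\max u-(K-1)s+CKs^2\qquad\text{for all }s>0 .
\]
Taking $s=1/(2C)$ gives $K\le C$.
\hfill$\Box$

\section{Higher order estimates and proofs of the main theorems}

We treat the two cases together. Proposition \ref{prop:C2}, the inequality $\triangle_bu\ge-C$ and \eqref{eq:main} give
\begin{equation}\label{eq:uniform}
 |D_H^2u|\le C,\qquad C^{-1}I\le W\le CI .
\end{equation}
So in each chart the derivatives $X_iX_ju$ are bounded and $(a^{ij})\ge cI$. Put $q=\partial_tu$. By \eqref{eq:chart}, the equation involves only $z$, $Xu$ and $X^2u$. The field $\partial_t$ commutes with the $X_j$, and $[X_i,X_j]$ is a constant multiple of $\partial_t$. Differentiating the equation therefore gives
\begin{equation}\label{eq:diff}
 \sum a^{ij}X_iX_jq+\sum b^iX_iq=\mathcal F_0,\qquad
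 \sum a^{ij}X_iX_j(X_lu)=\mathcal F_l+\sum c_l^iX_iq .
\end{equation}
Here $a^{ij},b^i,c_l^i,\mathcal F_0,\mathcal F_l$ are smooth functions of $z$, $Xu$ and the $X_iX_ju$. In particular they are bounded.

\subsection{Continuity of the Reeb derivative}

\begin{lem}\label{lem:cont}
The function $q$ has a modulus of continuity which depends only on the data.
\end{lem}

\begin{proof}
The form $C\langle\cdot,\cdot\rangle-D^2u$ is nonnegative, and its horizontal block is bounded. By the Cauchy--Schwarz inequality its mixed entries satisfy $|Xq|^2\le C(C-\partial_tq)$. Together with \eqref{eq:diff}, this gives
\begin{equation}\label{eq:HJ}
 \partial_tq+c|Xq|^2\le C,\qquad|Lq|\le C .
\end{equation}
Fix $\eta\in(0,1)$. We shall find $\gamma,r_0>0$ such that, for $r\le r_0$ and $z$ in a subchart,
\[
 \osc_{D(z,r)}q\ge\eta\quad\Longrightarrow\quad\osc_{D(z,r)}q\le\osc_{D(z,6r)}q-\gamma .
\]
Since $|q|\le C$, the hypothesis can then hold for only a controlled number of the radii $6^{-k}r_0$. This proves the lemma.

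Translate and dilate $D(z,r)$ to $D(0,1)$. The right sides in \eqref{eq:HJ} become $Cr^2$, and $L$ becomes $\sum a^{ij}X_iX_j+r\sum b^iX_i$. Subtract a constant so that $\inf_{D(0,6)}q=0$. There is a point $z_1$ with $\|z_1\|\le1$ and $q(z_1)\ge\eta$. Let $|y|\le\varepsilon\le\frac12$ and $|\varsigma-1|\le\frac12$. Along the curve $s\mapsto z_1(sy,-s\varsigma)$, $0\le s\le1$, we have
\[
 \frac{dq}{ds}=y\cdot Xq-\varsigma\,\partial_tq\ge y\cdot Xq+c\varsigma|Xq|^2-Cr^2\ge-C(\varepsilon^2+r^2).
\]
So for a suitable $\varepsilon=\varepsilon(\eta)$ and small $r$, we have $q\ge\eta/2$ on $D(z_2,\varepsilon)$, where $z_2=z_1(0,-1)$. Note that $D(0,1)\subset D(z_2,3)$ and $D(z_2,4)\subset D(0,6)$.

Translate $z_2$ to the origin and put $\rho=|x|^4+t^2$. Then $|X\rho|^2=16|x|^2\rho$ and $|X^2\rho|\le C|x|^2$. Hence $\sum a^{ij}X_iX_j\rho^{-k}\ge0$ away from the origin, for a large fixed $k$. Also $L|x|^2\ge c$ when $r$ is small. Consider
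\[
 w=\frac\eta2\,\varepsilon^{4k}\big(\rho^{-k}-4^{-4k}\big)+C_\eta r\big(|x|^2-16\big).
\]
If $C_\eta$ is large, then $Lw>Lq$ on the annulus $\varepsilon<\rho^{1/4}<4$, and $w\le q$ on its boundary. So $q\ge w$ on the annulus. For small $r$ it follows that $q\ge\gamma(\eta)>0$ on $\{\rho^{1/4}<3\}$, as required.
\end{proof}

\subsection{Estimates of all derivatives}

\begin{lem}\label{lem:vmo}
In each subchart, the matrix $\big(W(X_i,X_j)\big)$ has a VMO modulus which depends only on the data.
\end{lem}

\begin{proof}
Otherwise there are solutions $u_k$ with uniformly controlled data, points $z_k\to z_\infty$ and radii $r_k\to0$ with the following property. If $W_k(z)$ denotes the matrix belonging to $u_k$ at the point $z_k\delta_{r_k}z$, then the mean oscillation of $W_k$ on $D(0,1)$ stays away from zero. Put
\[
 U_k(z)=r_k^{-2}\big(u_k(z_k\delta_{r_k}z)-u_k(z_k)-r_k\,x\cdot Xu_k(z_k)\big).
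\]
The derivatives $X_iX_jU_k$ are uniformly bounded. By Lemma \ref{lem:cont}, a subsequence of $\partial_tU_k$ converges locally uniformly to a constant $q_0$. So we may assume that $U_k\to U(x)+q_0t$ locally uniformly, where $U$ has bounded Euclidean Hessian $\partial^2U$ on $\mathbb R^m$.

Let $\pi_0$ be $\pi$ at $z_\infty$, acting on matrices in the frame $X_j$. By \eqref{eq:chart}, after passing to a further subsequence,
\[
 W_k=W_0+\pi_0(X^2U_k)+o(1),\qquad\log\det W_k=f_0+o(1)
\]
locally uniformly, with a constant matrix $W_0$ and a constant $f_0$. For a large $C$ define
\[
 \mathcal G(S)=\min_{C^{-1}I\le Z\le CI}\Big\{\log\det Z+\tr\big(Z^{-1}(W_0+\pi_0S)\big)-m\Big\}.
\]
This operator is concave. It is uniformly elliptic because $\pi_0S\ge\frac14S$ for $S\ge0$. It equals $\log\det(W_0+\pi_0S)$ whenever $C^{-1}I\le W_0+\pi_0S\le CI$. By \eqref{eq:uniform}, $\mathcal G(X^2U_k)\to f_0$ locally uniformly. By the stability of viscosity solutions, $\mathcal G(\partial^2U)=f_0$ on $\mathbb R^m$. Apply the interior Evans--Krylov estimate for concave uniformly elliptic equations \cite[Theorem 6.6]{CC} on balls of radius $\rho\to\infty$. It bounds a H\"older seminorm of $\partial^2U$ by $C\rho^{-\alpha}$. So $U$ is a quadratic polynomial.

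Thus $W_k$ converges weakly to the constant matrix $W_\infty=W_0+\pi_0(\partial^2U)$, and $\log\det W_\infty=f_0$. By strict concavity,
\[
 c|W_k-W_\infty|^2\le\tr\big(W_\infty^{-1}(W_k-W_\infty)\big)+\log\det W_\infty-\log\det W_k .
\]
The integral of the right side over $D(0,1)$ tends to zero. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:all}
For every $k$ we have $\|u\|_{C^k(M)}\le C_k$. Moreover, every $\Gamma^{4,\alpha}$ solution of \eqref{eq:main} is smooth.
\end{prop}

\begin{proof}
The $a^{ij}$ are smooth functions of $z$ and $W$, so they have a controlled VMO modulus by Lemma \ref{lem:vmo}. Apply Proposition \ref{prop:linear} (1) to the first equation in \eqref{eq:diff} and sum over the charts. The first order terms are absorbed by interpolation, and we get $\|Tu\|_{S^{2,p}(M)}\le C_p$. The second equation then gives $\|u\|_{S^{3,p}(M)}\le C_p$. For large $p$, it follows that $(u,Tu)$ is bounded in $\Gamma^{2,\alpha}\times\Gamma^{1,\alpha}$.

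Suppose that $(u,Tu)$ is bounded in $\Gamma^{k+2,\alpha}\times\Gamma^{k+1,\alpha}$. Then the coefficients and right sides in \eqref{eq:diff}, as well as $Xq$, are bounded in $\Gamma^{k,\alpha}$. By Proposition \ref{prop:linear} (2), $q$ and $X_lu$ are bounded in $\Gamma^{k+2,\alpha}$. Induction bounds all horizontal derivatives of $u$, and hence all derivatives.

If $u\in\Gamma^{4,\alpha}$, then $q\in\Gamma^{2,\alpha}$ and \eqref{eq:diff} holds classically. Proposition \ref{prop:linear} (2) gives $q\in\Gamma^{3,\alpha}$, and the same induction shows that $u$ is smooth.
\end{proof}

\subsection{Existence and uniqueness}

{\it Proof of Theorems \ref{thm:CR} and \ref{thm:Q}.}
Let $(u,b)$ and $(u',b')$ be two solutions of \eqref{eq:main}, with matrices $W$ and $W'$. Then
\[
 \tr\big(\tilde a\,D_H^2(u-u')\big)=b-b',\qquad\tilde a=\int_0^1\big(sW+(1-s)W'\big)^{-1}ds>0 .
\]
Evaluating at the extrema of $u-u'$ gives $b=b'$. By Bony's maximum principle $u-u'$ is constant. This proves uniqueness.

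Let $\mathcal S$ be the set of $s\in[0,1]$ for which \eqref{eq:main}, with $sF$ in place of $F$, has a smooth solution. It contains $0$. It is closed by \eqref{eq:uniform} and Proposition \ref{prop:all}, whose constants are uniform in $s$.

To see that $\mathcal S$ is open, consider the linearization at a solution,
\[
 \Big\{h\in\Gamma^{4,\alpha}(M):\int_Mh=0\Big\}\times\mathbb R\longrightarrow\Gamma^{2,\alpha}(M),\qquad(h,\dot b)\longmapsto\tr(W^{-1}D_H^2h)-\dot b .
\]
Replace $W^{-1}$ by $(1-\varsigma)I+\varsigma W^{-1}$, $0\le\varsigma\le1$. Each of these maps is injective, by the argument just given. By Proposition \ref{prop:linear} (2) and compactness, they are uniformly bounded below. For $\varsigma=0$ the map is $\triangle_bh-\dot b$, which is onto. Hence they are all isomorphisms. The implicit function theorem gives $\Gamma^{4,\alpha}$ solutions for nearby $s$, and these are smooth by Proposition \ref{prop:all}. Therefore $\mathcal S=[0,1]$.
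\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Al} S. Alesker, Solvability of the quaternionic Monge--Amp\`ere equation on compact manifolds with a flat hyperK\"ahler metric, Adv. Math. 241 (2013).

\bibitem{AV} S. Alesker and M. Verbitsky, Quaternionic Monge--Amp\`ere equation and Calabi problem for HKT-manifolds, Israel J. Math. 176 (2010).

\bibitem{BM} M. Bardi and P. Mannucci, Comparison principles and Dirichlet problem for equations of Monge--Amp\`ere type associated to vector fields, arXiv:0912.4368.

\bibitem{Bl} Z. B\l ocki, On uniform estimate in Calabi--Yau theorem, Sci. China Ser. A 48 (2005).

\bibitem{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, Ann. Inst. Fourier 19 (1969).

\bibitem{BB1} M. Bramanti and L. Brandolini, $L^p$ estimates for nonvariational hypoelliptic operators with VMO coefficients, Trans. Amer. Math. Soc. 352 (2000), 781--822.

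\bibitem{BB2} M. Bramanti and L. Brandolini, $L^p$ estimates for uniformly hypoelliptic operators with discontinuous coefficients on homogeneous groups, Rend. Sem. Mat. Univ. Politec. Torino 58 (2000), 389--433.

\bibitem{BB3} M. Bramanti and L. Brandolini, H\"ormander Operators, World Scientific, 2023.

\bibitem{CC} L. Caffarelli and X. Cabr\'e, Fully Nonlinear Elliptic Equations, Amer. Math. Soc., 1995.

\bibitem{CTW} J. Chu, V. Tosatti and B. Weinkove, The Monge--Amp\`ere equation for non-integrable almost complex structures, J. Eur. Math. Soc. 21 (2019).

\bibitem{DGN} D. Danielli, N. Garofalo and D.-M. Nhieu, Notions of convexity in Carnot groups, Comm. Anal. Geom. 11 (2003).

\bibitem{DMMPR} G. De Philippis, A. Marchese, A. Merlo, A. Pinamonti and F. Rindler, On the converse of Pansu's theorem, Arch. Ration. Mech. Anal. 249 (2025).

\bibitem{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, Ann. of Math. 184 (2016).

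\bibitem{DK} S. Dinew and S. Ko\l odziej, Liouville and Calabi--Yau type theorems for complex Hessian equations, Amer. J. Math. 139 (2017).

\bibitem{DS} S. Dinew and M. Sroka, On the Alesker--Verbitsky conjecture on hyperK\"ahler manifolds, Geom. Funct. Anal. 33 (2023).

\bibitem{DT} S. Dragomir and G. Tomassini, Differential Geometry and Analysis on CR Manifolds, Birkh\"auser, 2006.

\bibitem{EK} A. El Kacimi-Alaoui, Op\'erateurs transversalement elliptiques sur un feuilletage riemannien et applications, Compositio Math. 73 (1990).

\bibitem{FKP} R. Fefferman, C. Kenig and J. Pipher, The theory of weights and the Dirichlet problem for elliptic equations, Ann. of Math. 134 (1991).

\bibitem{Fo} G. B. Folland, Subelliptic estimates and function spaces on nilpotent Lie groups, Ark. Mat. 13 (1975).

\bibitem{FS1} G. B. Folland and E. M. Stein, Estimates for the $\overline\partial_b$ complex and analysis on the Heisenberg group, Comm. Pure Appl. Math. 27 (1974).

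\bibitem{FS2} G. B. Folland and E. M. Stein, Hardy Spaces on Homogeneous Groups, Princeton Univ. Press, 1982.

\bibitem{GT} N. Garofalo and F. Tournier, New properties of convex functions in the Heisenberg group, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{GM} C. Guti\'errez and A. Montanari, Maximum and comparison principles for convex functions on the Heisenberg group, Comm. Partial Differential Equations 29 (2004).

\bibitem{HZ} Z. Hao and X. Zhang, Harnack estimates for nondivergence kinetic equations, arXiv:2609.15534.

\bibitem{HMW} Z. Hou, X.-N. Ma and D. Wu, A second order estimate for complex Hessian equations on a compact K\"ahler manifold, Math. Res. Lett. 17 (2010).

\bibitem{Ke} W. S. Kendall, Coupling all the L\'evy stochastic areas of multidimensional Brownian motion, Ann. Probab. 35 (2007).

\bibitem{Kr} N. V. Krylov, Smoothness of the value function for a controlled diffusion process in a domain, Math. USSR-Izv. 34 (1990).

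\bibitem{LM} Y. Y. Li and D. D. Monticelli, On fully nonlinear CR invariant equations on the Heisenberg group, arXiv:1011.0092.

\bibitem{LMMNSZ} A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre and Y. Zhu, An Aleksandrov estimate for kinetic equations with rough coefficients, arXiv:2610.13921.

\bibitem{To} X. Tolsa, Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality, Proc. London Math. Soc. 98 (2009).

\bibitem{TW} V. Tosatti and B. Weinkove, The complex Monge--Amp\`ere equation on compact Hermitian manifolds, J. Amer. Math. Soc. 23 (2010).

\bibitem{TZ} N. S. Trudinger and W. Zhang, Hessian measures on the Heisenberg group, J. Funct. Anal. 264 (2013).

\bibitem{W} W. Wang, The quaternionic Monge--Amp\`ere operator and plurisubharmonic functions on the Heisenberg group, arXiv:1909.13109.

\bibitem{Xu} C.-J. Xu, Regularity for quasilinear second-order subelliptic equations, Comm. Pure Appl. Math. 45 (1992).

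\bibitem{Y} S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}
\end{document}
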